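\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Gt}{\mathrm G_2}
\newcommand{\W}{\wedge}
\newcommand{\f}{\varphi}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{On the graph of a complete toric $\Gt$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every finite connected graph satisfying the necessary conditions of Madsen and Swann is the multi-moment graph of a complete toric $\Gt$-manifold. The same holds for disconnected graphs after arbitrarily small translations of their components. The metrics have bounded curvature and quartic volume growth. Moreover, when the edge directions span $\R^3$, the holonomy is $\Gt$ and the connected isometry group is the 3-torus. In particular, we obtain examples with knotted graph, and the construction also gives complete manifolds with holonomy $\Gt$ and infinite topological type.
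\end{abstract}

\maketitle

\section{Introduction}
A $\Gt$-structure on a 7-manifold $M$ is a 3-form $\f$ which, at each point and in a suitable coframe $(dx_1,dx_2,dx_3,dt,\vt_1,\vt_2,\vt_3)$, is equal to
\begin{equation}\label{flat}
\f_0=dx_{123}-\sum_i dx_i\W\left(dt\W\vt_i+\vt_{(i)}\right).
\end{equation}
Here, multiple indices denote wedge products and $\vt_{(i)}\coloneqq\vt_j\W\vt_k$ for $(i,j,k)$ cyclic. The form $\f$ determines a metric $g$, an orientation and a 4-form $\Theta(\f)\coloneqq *\f$. It is {\em torsion-free} if $\f$ and $\Theta(\f)$ are closed, and then $g$ is Ricci-flat with holonomy contained in $\Gt$.

Following Madsen and Swann \cite{MaSw}, a connected manifold with a torsion-free $\Gt$-structure is called {\em toric} if a 3-torus $\T$ acts on it effectively by automorphisms, and the 1-forms obtained by contracting $\f$ and $*\f$ with two and three generators, respectively, are exact. Their primitives form the {\em multi-moment map} $(\nu,\mu):M\to\R^3\times\R$. By \cite{MaSw}, this map induces a local homeomorphism $M/\T\to\R^4$, and it sends the singular orbits to a balanced trivalent graph with straight edges of rational slope. The graph plays the role of the Delzant polytope, and the basic existence problem is to decide which graphs come from complete manifolds. The hyperk\"ahler counterpart of this problem was solved by Bielawski \cite{Bie}.

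The known complete toric examples with holonomy $\Gt$ come from two sources. The first consists of cohomogeneity one metrics \cite{BrSa,BGGG,FHN2}. The second is the construction of Foscolo, Haskins and Nordstr\"om \cite{FHN1} on circle bundles over asymptotically conical Calabi-Yau 3-folds, where the graph projects onto the planar diagram of a toric base. All of these metrics have volume growth of order six or seven. We refer to \cite{FHN3} for the recent theory in the former case, and to \cite{YaZh} for Liouville theorems under $\T^3$-symmetry.

In the present paper, we solve the existence problem for finite connected graphs: by Theorem \ref{MainThm}, the conditions of Madsen and Swann are sufficient. For a disconnected graph, the value of $\mu$ on each component is prescribed only up to an arbitrarily small error. We do not discuss uniqueness. Our metrics have quartic volume growth, and their graphs may contain any knot. Adding a sparse sequence of lines, in the spirit of Anderson, Kronheimer and LeBrun \cite{AKL}, we get complete manifolds with holonomy $\Gt$ and $b_2=\infty$. To our knowledge, these are the first ones of infinite topological type.

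To determine holonomy and symmetries, we use an idea of Podest\`a and Raffero \cite{PoRa} (see also \cite{PoRa2}). On a compact symplectic half-flat 6-manifold, they observed that an algebraic identity makes the contraction of the symplectic form with an infinitesimal automorphism harmonic, and they let the automorphisms act on these harmonic forms to prove that they commute. In our setting, contraction gives the differentials of {\em all} harmonic functions of linear growth. Hence, isometries act on the graph, and the graph is an invariant of the metric.

The metrics are constructed in section \ref{sect3}. We write down a closed 3-form and a closed 4-form in terms of the Newtonian potential of the graph, and we insert at each vertex the Taub-NUT type metric on $\CC^3$ found by Y.~Li \cite{Li}. The resulting error need not be square integrable. After one linear correction it is small in $L^2$, and a non-compact version of Joyce's perturbation argument \cite{Joy} applies.

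\section{The graph and the automorphism group}
Let $\Lambda\subset\R^3$ be a lattice and let $\T\coloneqq\R^3/\Lambda$ act on $M$. We denote by $X_1,X_2,X_3$ the vector fields generated by the standard basis of $\R^3$, and we let
\[
I_2\coloneqq(\iota_{X_2}\iota_{X_3},\ \iota_{X_3}\iota_{X_1},\ \iota_{X_1}\iota_{X_2}),\qquad I_3\coloneqq\iota_{X_1}\iota_{X_2}\iota_{X_3}.
\]
On invariant forms, $dI_2=I_2d$ and $dI_3=-I_3d$. The multi-moment map of a toric $\Gt$-manifold is defined up to a translation by $d\nu=I_2\f$ and $d\mu=I_3{*\f}$. Its {\em graph} is the image of the points with non-trivial isotropy.

We write $z=(x,t)$ for the points of $\R^4=\R^3\times\R$. A non-empty locally finite union $\Gamma\subset\R^4$ of closed segments, closed half-lines and lines, meeting only at common endpoints, is an {\em admissible graph} if
\begin{enumerate}[i)]
\item each edge $e$ is parallel to a primitive vector $v_e\in\Lambda\subset\R^3\times\{0\}$;
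\item each endpoint belongs to exactly three edges, their outgoing primitive vectors add up to zero, and two of them are part of a basis of $\Lambda$.
\end{enumerate}
We let $\Lambda_\Gamma\subseteq\Lambda$ be the subgroup generated by the $v_e$'s. By the local description of the singular orbits in \cite{MaSw}, the graph is empty or admissible whenever $(\nu,\mu)$ induces a homeomorphism $M/\T\to\R^4$. Our main result goes in the opposite direction.

\begin{theorem}\label{MainThm}
Let $\Gamma$ be an admissible graph with $n_1<\infty$ edges and $n_0$ vertices, and let $\varepsilon>0$. Then, there exists a complete toric $\Gt$-manifold $(M,\f)$ whose multi-moment map induces a homeomorphism $M/\T\to\R^4$, and whose graph is obtained by translating each component of $\Gamma$ by less than $\varepsilon$ in the $t$-direction. Moreover:
\begin{enumerate}[1)]
\item\label{t1} the curvature and the fields $X_i$ are bounded, and the volume of a ball of radius $r\geq1$ is comparable to $r^4$;
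\item\label{t2} $\pi_1(M)\cong\Lambda/\Lambda_\Gamma$, and $b_2(M)=n_1-n_0-3$ if $\Lambda_\Gamma$ has rank three;
\item\label{t3} the metric determines the graph up to an affine transformation of $\R^4$;
\item\label{t4} if $\Lambda_\Gamma$ has rank three, then the identity component of the isometry group is $\T$ and the holonomy group is $\Gt$.
\end{enumerate}
Given a primitive $v\in\Lambda$, the same conclusions hold, with $n_1=\infty$, for the union of $\Gamma$ and the lines $\R v\times\{2^nL\}$, $n\geq1$, provided that $L$ is large enough.
\end{theorem}

The last two points rest on a $\Gt$-version of the harmonicity argument in \cite{PoRa}.

\begin{lemma}\label{harm}
On a toric $\Gt$-manifold, the functions $\nu_1,\nu_2,\nu_3,\mu$ are harmonic.
\end{lemma}
\begin{proof}
Every vector field satisfies $\iota_X\f\W\f=2\,X^\flat\W*\f$. For $X=X_i$ the left-hand side is closed, so $dX_i^\flat\W*\f=0$. This is equivalent to $dX_i^\flat\W\f=-*dX_i^\flat$ (see \cite{Bry2}). The first equation shows that $*d\nu_i=\pm X_j^\flat\W X_k^\flat\W*\f$ is closed. By the second one, the differential of $*d\mu=\pm X_1^\flat\W X_2^\flat\W X_3^\flat\W\f$ is a sum of terms $\pm dX_i^\flat(X_j,X_k)\,dV_g$. These vanish, since the $X_i$'s commute and their inner products are invariant.
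\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Take the manifold of Proposition \ref{exist} below for a large $R$, and multiply its 3-form by $R^{-1}$. This multiplies $\nu$ by $R^{-1}$ and $\mu$ by $R^{-4/3}$. We obtain the existence statement, with $L=R^{2/3}$, and \ref{t1}).

The free part of $M$ is a principal $\T$-bundle over the simply connected space $B\coloneqq\R^4\smallsetminus\Gamma$. Its complement has codimension four, so it has the same $\pi_1$ and $b_2$ as $M$. The group $H_2(B;\Z)\cong H^1_c(\Gamma;\Z)$ is generated by the spheres linking the edges, on which the Chern class takes the values $\pm v_e$. The homotopy sequence gives $\pi_1(M)$. By ii), $\Gamma$ has no compact components, whence $b_2(B)=n_1-n_0$. If $\Lambda_\Gamma$ has rank three, the differential $d_2$ of the real Serre spectral sequence is injective on $H^1(\T)$, hence on $H^2(\T)$, and $b_2(M)=b_2(B)-3$. This proves \ref{t2}).

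Let $\mathscr H$ be the space of harmonic functions of at most linear growth. By a theorem of P.~Li and Tam \cite{LiTa}, $\dim\mathscr H\leq k+1$ on a complete manifold with non-negative Ricci curvature and volume growth $O(r^k)$. As the $X_i$'s are bounded, \ref{t1}) and Lemma \ref{harm} imply that $(1,\nu_1,\nu_2,\nu_3,\mu)$ is a basis of $\mathscr H$. Thus, the metric determines the map $(\nu,\mu)$ up to an affine transformation. The graph is the set of points whose fibre has dimension less than three, and \ref{t3}) follows.

As for \ref{t4}), let $Y$ be a Killing field. Its flow acts on $\mathscr H$, so it covers a one-parameter group of affine maps of $\R^4$ preserving each edge. The linear parts preserve an inner product, because the norm $\sup|dw|$ on $\mathscr H/\R$ is invariant. Hence, they fix every $v_e$, and they are trivial. A translation parallel to all the edges is trivial, too. Therefore, $Y=\sum y_iX_i$ on the free part. The restriction of $Y$ to an orbit is a Killing field of a flat torus, so the functions $y_i$ are invariant. Evaluating $\mathcal L_Yg=0$ on $X_j$ and on a vector $Z$ orthogonal to the orbit, we get $\sum_i dy_i(Z)\,g(X_i,X_j)=0$. Thus, the $y_i$'s are constant.

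The same argument applies to the universal cover, which is a finite cover and is toric for $\R^3/\Lambda_\Gamma$, with the same orbit space. There, a parallel vector field is Killing, hence tangent to the orbits. It is also the gradient of an element of $\mathscr H$, hence orthogonal to the orbits. So it vanishes, and the holonomy is $\Gt$ by \cite{Bry1}.
\end{proof}

Since $\mu$ is only defined up to a constant, no translation is needed when $\Gamma$ is connected.

\begin{corollary}
A non-empty finite connected graph in $\R^4$ is the graph of a complete toric $\Gt$-manifold whose multi-moment map identifies $M/\T$ with $\R^4$ if and only if it is admissible.
\end{corollary}

In the following examples, $\Lambda=\Z^3$.

\begin{example}
Let $\Gamma$ consist of $n\geq3$ disjoint rational lines, three of which are parallel to the three axes of $\R^3$. Then $M$ is simply connected, it has holonomy $\Gt$, and $b_2(M)=n-3$. The last assertion of the theorem gives a complete simply connected manifold with holonomy $\Gt$, bounded curvature and $b_2=\infty$. As there are no vertices, these examples do not depend on \cite{Li}.
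\end{example}

\begin{example}
Choose closely spaced points along a knot in $\R^3$, and join each of them to the next one by three segments parallel to the first, second and third axis, in this order. At each corner, attach the half-line prescribed by ii). For a generic choice of the points, the polygon is isotopic to the knot and there are no further intersections, so the graph is admissible and connected. Hence, every knot is a cycle in the graph of a complete simply connected toric manifold with holonomy $\Gt$.
\end{example}

\section{Non-compact examples with prescribed graph}\label{sect3}
Fix a finite admissible graph $\Gamma$. For large $R$, let $\Gamma_R$ be its image under $(x,t)\mapsto(Rx,R^{4/3}t)$, or the union of this image and the lines $L_n\coloneqq\R v\times\{2^nR^2\}$, $n\geq1$. We treat both cases at once. The letters $c$ and $C$ denote positive constants independent of $R$.

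Let $Z_R$ be the finite set of points $(0,R^{4/3}t)$, where $t$ ranges over its values on $\Gamma$. We use the weights
\[
\ell\coloneqq1+\dist(\cdot,\Gamma_R),\qquad s\coloneqq R+\dist(\cdot,Z_R),\qquad
\rho\coloneqq\min\{s,\,1+\dist(\cdot,\mbox{vertices})\},
\]
and $\ell_e\coloneqq1+\dist(\cdot,e)$. We have $\ell\leq C\rho$. On the ball $B(p,cR)$ around a vertex $p$ the weight $s$ is comparable to $R$, and outside these balls it is comparable to $\rho$. Disjoint edges are at distance at least $cR$. Furthermore,
\begin{enumerate}[a)]
\item\label{ga} a ball of radius $r$ meets at most $C\log(2+r)$ edges;
\item\label{gb} $\ell_e+\ell_{e'}\geq c\rho$ whenever $e$ and $e'$ are not parallel.
\end{enumerate}
Property \ref{gb}) is clear if $e$ and $e'$ share a vertex. Otherwise, we may assume that $e$ is not one of the $L_n$'s, and $\ell_e+\ell_{e'}$ is bounded below by each of $cR$, $c|x|-CR$ and $|t-t(e)|$, hence by $cs$.

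\begin{lemma}\label{integrals}
We have $\int_{\R^4}\ell^{-7/2}s^{-6/5}\leq CR^{-1/5}$. Moreover, let $K$ be smooth and homogeneous of degree $-3$ on $\R^4\smallsetminus\{0\}$, and let $1<m'<m<3$. If $|\partial^jq|\leq\ell^{-m-j}s^{-3/5}$ for $j\leq k$, then the convolution $Kq$ satisfies $|\partial^jKq|\leq C\ell^{1-m'-j}s^{-3/5}$ for $j\leq k$.
\end{lemma}
\begin{proof}
On the set where $e$ is the nearest edge, we integrate first in the direction of $e$. The integral of $s^{-6/5}$ over the part of a line where $s\geq S$ is at most $CS^{-1/5}$, and $(1+|y|)^{-7/2}$ is integrable on $\R^3$. We can always take $S=R$, and we can take $S=c2^nR^2$ for $e=L_n$, because $\ell\leq Cs$. Summing over $e$ gives the first claim.

Integrating in the same order and using \ref{ga}), we obtain for $r\geq c\ell(z)$
\[
\int_{B(z,r)}\ell^{-m}s^{-3/5}\leq C\,r^{4-m}\log(2+r)\,s(z)^{-3/5}.
\]
Indeed, $s\geq s(z)/2$ on the ball if $r\leq s(z)/2$, while for larger $r$ the integral of $s^{-3/5}$ along a chord is at most $Cr^{2/5}$. Now split $q$ with a cut-off function adapted to $B(z,c\ell(z))$. For the inner part, let the derivatives fall on $q$ and on the cut-off. For the outer part, let them fall on $K$ and sum the above inequality over dyadic values of $r$.
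\end{proof}

We associate with $\Gamma_R$ the symmetric $3\times3$ matrix
\[
U(z)\coloneqq\sum_e\frac{v_e\otimes v_e}{|v_e|}\int_e\frac{|dz'|}{4\pi^2|z-z'|^2},\qquad z\in\R^4\smallsetminus\Gamma_R.
\]
A whole line contributes $v_e\otimes v_e/(4\pi|v_e|r)$ at distance $r$. By \ref{ga}), the edges at distance at least $r\geq1$ from $z$ contribute at most $Cr^{-9/10-j}$ to $|\partial^jU(z)|$. The matrix $U$ is harmonic. Summing over repeated indices from now on, we also have $\partial_iU_{ij}=0$, as the boundary terms cancel at each vertex by ii). Thus, the 1-forms $U_{ij}dx_i$ are harmonic and coclosed on $\R^4$, and the 2-forms
\[
F_j\coloneqq-*_{\R^4}d(U_{ij}dx_i)=-\partial_tU_{ij}\,dx_{(i)}-S_{ij}\,dt\W dx_i,\qquad S_{ij}\coloneqq\epsilon_{iml}\partial_mU_{lj},
\]
are closed. The integral of $F=(F_1,F_2,F_3)$ over a sphere linking $e$ is $\pm v_e$. Hence, there is a principal $\T$-bundle over $\R^4\smallsetminus\Gamma_R$ with a connection $\vt$ such that $d\vt=F$.

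Let $u\coloneqq\tr U$, let $U^\#$ be the adjugate of $U$, and put
\[
f\coloneqq1+u+\tr U^\#,\qquad\gamma\coloneqq(1+u)\mathrm{Id}-U,\qquad h\coloneqq(1+u)\mathrm{Id}+U^\#,\qquad V\coloneqq\mathrm{Id}+U.
\]
We consider the following truncation of the formulae in \cite{MaSw}:
\begin{equation}\label{ansatz}
\begin{split}
\f[U]&\coloneqq f\,dx_{123}-dx_i\W\left(\gamma_{ij}\,dt\W\vt_j+\vt_{(i)}\right),\\
\psi[U]&\coloneqq dt\W\vt_{123}-dx_{(i)}\W\left(h_{ij}\,dt\W\vt_j+V_{ij}\,\vt_{(j)}\right).
\end{split}
\end{equation}
Note that $I_2\f[U]=dx$ and $I_3\psi[U]=dt$. Both forms are closed. Indeed, since $U$ is symmetric and divergence-free, we have $\tr S=0$ and $S_{ji}-S_{ij}=\epsilon_{ijm}\partial_mu$, and the equations $d\f[U]=0$, $d\psi[U]=0$ reduce to
\[
\partial_tf=\gamma_{ij}\,\partial_tU_{ij},\qquad\epsilon_{nim}\partial_m\gamma_{ij}=S_{jn},\qquad\partial_ih_{ij}=-\epsilon_{jml}V_{im}S_{il}.
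\]
The first one follows from $2\tr U^\#=u^2-\tr U^2$. The second one and the linear part of the third one are the identity for $S_{ji}-S_{ij}$. The quadratic part of the third one is obtained by taking the divergence of the $j$-th column $\frac12\epsilon_{jml}U_m\times U_l$ of $U^\#$, where $U_m$ denotes the $m$-th column of $U$.

Let $E[U]\coloneqq\Theta(\f[U])-\psi[U]$. Its coefficients in the coframe $(dx,dt,\vt)$ depend only on the value of $U$, smoothly near $U=0$, and \eqref{ansatz} is $\mathrm{SO}(3)$-equivariant. If $U=\mathrm{diag}(H-1,0,0)$, then $\f[U]$ and $\psi[U]$ are obtained from $\f_0$ and $*\f_0$ by multiplying $dx_2,dx_3,dt$ by $H^{1/2}$ and $\vt_1$ by $H^{-1/2}$. Consequently,
\begin{equation}\label{rankone}
E[U]=0\ \mbox{ if $U\geq0$ has rank one},\qquad dE|_{U=0}=0,
\end{equation}
where the second property holds because such matrices span all symmetric matrices.

We now extend the forms over the interior of an edge $e$. After a rotation and a translation, $e$ lies on the $x_1$-axis. On a ball centred on $e$ we can write
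\begin{equation}\label{split}
U=\mathrm{diag}(H-1,0,0)+W,
\end{equation}
where $W$ is smooth and $H=H(t,x_2,x_3)$ is positive and harmonic, with the single pole $|v_e|/(4\pi r)$. Accordingly, $\vt=\vt^0+A$, where $\vt^0$ is the connection for $W=0$ and $A$ is a smooth primitive of the contribution of $W$ to $F$. By the Gibbons-Hawking construction \cite{GiHa}, collapsing the circle generated by $v_e$ over $e$ gives a smooth manifold, locally the product of $\R\times\T^2$ and a hyperk\"ahler 4-manifold. On it, $x$, $t$, $\vt_2$, $\vt_3$ and
\[
\omega_1\coloneqq dt\W\vt_1-H\,dx_{23},\quad\omega_2\coloneqq dx_2\W\vt_1-H\,dx_3\W dt,\quad\omega_3\coloneqq dx_3\W\vt_1-H\,dt\W dx_2
\]
are smooth. So are the forms $dy\W dy'\W\vt_1$ for $y,y'\in\{t,x_2,x_3\}$, being products of $dy$ and some $\omega_a$. The terms of \eqref{ansatz} not containing $W$ are the usual polynomials in $dx_1,\vt_2,\vt_3,\omega_a$ describing a product structure. Let $\widetilde W$ be the adjugate of the block $(W_{ab})_{a,b=2,3}$. Among the terms containing $W$, those which are not smooth by the previous remarks add up to
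\[
-(W_{22}+W_{33})\,dx_1\W\omega_1\quad\mbox{and}\quad-\sum_{a,b=2,3}\widetilde W_{ab}\,dx_1\W\omega_a\W\vt_b,
\]
respectively. Therefore, $\f[U]$ and $\psi[U]$ extend smoothly, and they are polynomials in the components of $W$ and $A$ with smooth coefficients.

Fix $\ell_0$ so large that $U$ is small on $\{\ell\geq\ell_0\}$, and then fix $\rho_0\gg\ell_0$. Let $z\in e$ with $\rho(z)\geq\rho_0/2$. By \ref{gb}), the ball $B(z,c\rho(z))$ meets only edges parallel to $e$, and it contains no vertex. In \eqref{split}, we let $H-1$ be the potential of the whole lines containing these edges. On $B(z,2\ell_0)$, the terms $W$ and $A$ and their derivatives are then bounded by $C\rho^{-9/10}$, while $H-1-|v_e|/(4\pi r)$ and its derivatives are bounded by $CR^{-9/10}$. It follows that $\f[U]$ is a $\Gt$-structure on $\{\rho\geq\rho_0\}$, with bounded geometry uniformly in $R$.

For an invariant form $\beta$, we write $\beta=O(w)$ if $|\nabla^j\beta|\leq C\ell^{-j}w$ for all $j$ up to a fixed large order. On $\{\ell\geq\ell_0\}$ we have $U=O(\ell^{-9/10})$ and $F=O(\ell^{-19/10})$, so this amounts to the same bounds on the partial derivatives of the coefficients of $\beta$. In that region, \ref{gb}) shows that $U$ is locally a non-negative multiple of a fixed matrix $v_e\otimes v_e$, up to $O(\rho^{-9/10})$. Using \eqref{rankone} there, and the bounds on $W$ and $A$ near the edges, we get
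\begin{equation}\label{err0}
E[U]=O(\ell^{-9/10}\rho^{-9/10})\quad\mbox{on }\{\rho\geq\rho_0\}.
\end{equation}

Next, let $p$ be a vertex. We denote by $U_p$ the potential of the three half-lines issuing from $p$ along its edges, and by $\T_p$ the 2-torus generated by their directions. We may assume that they are orthogonal to the $x_3$-axis. For the potential $U_p$, the form $\vt_3$ is closed and
\[
\f[U_p]=\vt_3\W\omega+\mathrm{Re}\,\Omega,\qquad\psi[U_p]=\tfrac12\,\omega^2-\vt_3\W\mathrm{Im}\,\Omega,
\]
where, letting $\zeta_a\coloneqq V_{a1}dx_2-V_{a2}dx_1+i\vt_a$,
\[
\omega=dx_2\W\vt_1-dx_1\W\vt_2+(1+u)\,dt\W dx_3,\qquad\Omega=\zeta_1\W\zeta_2\W(dx_3-i\,dt).
\]
These forms live on a six-dimensional $\T_p$-manifold $N$ over $\R^4\smallsetminus\{p\}$. Up to a linear change of coordinates, they are the first order ansatz of \cite[Ch.~2]{Li}, whose parameter is an arbitrary flat metric on $\T_p$. We need the following results proved there.

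{\em The manifold $N$ is equivariantly identified with $\CC^3\smallsetminus\{0\}$, the origin lying over $p$, so that $\Omega$ is a constant multiple of the standard complex volume form. There is a complete invariant K\"ahler form $\omega_p$ on $\CC^3$ such that $(\omega_p,\Omega)$ is Calabi-Yau and, outside a compact set, $\omega_p=\omega+da$, where $a$ is invariant and $|\nabla^ja|\leq C_{j,\delta}\,\ell^{-\delta-j}|z-p|^{-1+\delta}$ for all $j$ and all small $\delta>0$.}

Here $\ell$ refers to the three half-lines, and it agrees with our weight on $B(p,cR)$. The $\Gt$-structure $\f_p\coloneqq\vt_3\W\omega_p+\mathrm{Re}\,\Omega$ on $\CC^3\times_{\T_p}\T\cong\CC^3\times S^1$ is torsion-free. Enlarging $\rho_0$ if necessary, for $\rho_0\leq|z-p|\leq cR$ we have
\[
\f_p=\f[U_p]+db,\qquad\Theta(\f_p)=\psi[U_p]+db',\qquad b,b'=O(\ell^{-1/5}\rho^{-4/5}),
\]
with $b\coloneqq-\vt_3\W a$ and $b'\coloneqq a\W(\omega+\frac12da)$.

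On $B(p,cR)$, the difference $U-U_p$ is smooth, with $j$-th derivatives bounded by $CR^{-9/10-j}$. Using a radial primitive of the difference of the curvatures, we identify the two bundles so that the connections differ by a smooth 1-form with the same bounds. We fill in the fibre over each vertex by means of $\CC^3\times_{\T_p}\T$. This gives a $\T$-manifold $M$ with orbit map $\pi=(x,t):M\to\R^4$. For $\rho_0\leq|z-p|\leq cR$, by \eqref{rankone} and the description near the edges,
\begin{equation}\label{compare}
\begin{gathered}
\f[U]-\f[U_p]=O(R^{-9/10}),\qquad\psi[U]-\psi[U_p]=O(R^{-9/10}),\\
E[U]-E[U_p]=O(\ell^{-9/10}R^{-9/10}).
\end{gathered}
\end{equation}

The fixed shell $\{\rho_0\leq|z-p|\leq4\rho_0\}\subset M$ is homotopy equivalent to $S^5\times S^1$. Thus, the two closed forms in the first line of \eqref{compare} have invariant primitives $\beta,\beta'$ on it, of size $O(R^{-9/10})$. Let $\chi_0$ increase from $0$ to $1$ on $2\rho_0\leq|z-p|\leq3\rho_0$, and let $\chi_R$ decrease from $1$ to $0$ on $cR/2\leq|z-p|\leq cR$. We define closed invariant forms on $M$ by
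\[
(\f_1,\psi_1)\coloneqq
\begin{cases}
\left(\f_p+d(\chi_0\beta),\ \Theta(\f_p)+d(\chi_0\beta')\right),&|z-p|\leq3\rho_0,\\
\left(\f[U]+d(\chi_Rb),\ \psi[U]+d(\chi_Rb')\right),&3\rho_0\leq|z-p|\leq cR,\\
\left(\f[U],\ \psi[U]\right),&\mbox{elsewhere}.
\end{cases}
\]
Then $\f_1$ is a complete $\Gt$-structure, and we use its metric from now on. The local models show that the following holds uniformly in $R$. The injectivity radius is bounded below; the curvature, $\f_1$ and the $X_i$'s are bounded together with their derivatives; $\pi$ is a quasi-isometry; the preimages of unit balls have volume bounded above and below. We claim that
\begin{equation}\label{err1}
E_1\coloneqq\Theta(\f_1)-\psi_1=O(\ell^{-6/5}s^{-3/5}).
\end{equation}
For $|z-p|\leq3\rho_0$ we have $E_1=O(R^{-9/10})$. Outside the balls $B(p,cR/2)$, the claim follows from \eqref{err0} and the bounds on $b,b'$. In the remaining region,
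\[
E_1=\big(\Theta(\f[U]+db)-\Theta(\f[U])\big)-\big(\Theta(\f[U_p]+db)-\Theta(\f[U_p])\big)+E[U]-E[U_p].
\]
By \eqref{compare} and $db=O(\ell^{-2})$, this is $O(\ell^{-9/10}R^{-9/10})$, which suffices as $\ell\leq CR$ there.

The weight in \eqref{err1} is not square integrable, so we need to improve the approximation. We denote by $\pi_k$ the projection onto the $k$-dimensional irreducible $\Gt$-summand of a space of forms, and we recall that $\pi_7\,d\Theta(\f)=0$ for every closed $\Gt$-structure $\f$ (see \cite{Bry2}).

\begin{lemma}\label{improve}
There are invariant forms $\eta,\eta'=O(\ell^{-1/10}s^{-3/5})$ such that $\f_2\coloneqq\f_1+d\eta$ and $\psi_2\coloneqq\psi_1+d\eta'$ satisfy $\|\Theta(\f_2)-\psi_2\|_{H^6}\leq CR^{-1/10}$.
\end{lemma}
\begin{proof}
Fix $\ell_1\gg\rho_0$ and a function $\chi$ with bounded derivatives, equal to $0$ for $\ell\leq\ell_1$ and to $1$ for $\ell\geq2\ell_1$. On $\{\ell\geq\ell_1\}$, the coframe $(dx,dt,\vt)$ identifies invariant forms with invariant forms on the flat manifold $(\R^4\times\T,\f_0)$. Let $d_0$ be the differential of the latter, and let $J$ be the derivative of $\Theta$ at $\f_0$. In this proof, $\pi_7$ refers to $\f_0$.

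For a unit covector $n$, write $\f_0=n\W\omega_n+\mathrm{Re}\,\Omega_n$, where $(\omega_n,\Omega_n)$ is an $\mathrm{SU}(3)$-structure on $n^\perp$. Every 4-form decomposes uniquely as
\[
q=n\W q'+\omega_n\W\kappa+q'',
\]
where $q'\in\Lambda^3n^\perp$, $\kappa$ is a primitive $(1,1)$-form, and $q''$ belongs to the summands of dimension one and six of $\Lambda^4n^\perp$. As $n\W\kappa\in\Lambda^3_{27}$, we have $J(n\W\kappa)=-*(n\W\kappa)=\omega_n\W\kappa$. As $\mathfrak g_2\cap\Lambda^2n^\perp=\mathfrak{su}(3)$, the form $q''$ is a linear function of $\pi_7(n\W q)$. All these maps depend smoothly on $n$. Taking Fourier transforms on $\R^4$, we obtain matrix-valued kernels $K,K',K''$ as in Lemma \ref{integrals} such that
\[
q+Jd_0Kq-d_0K'q=K''\pi_7d_0q.
\]
By density and the Hardy-Littlewood-Sobolev inequality, this holds for all $q\in W^{1,3}(\R^4)$, in particular for $q\coloneqq\chi E_1$.

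On $\{\ell\geq\ell_1\}$ we have $\f_1-\f_0=O(\ell^{-9/10})$, and $d-d_0$ is an algebraic operator of size $O(\ell^{-19/10})$. Since $dE_1=d\Theta(\f_1)$ has no seven-dimensional component with respect to $\f_1$, we deduce from \eqref{err1} that $\pi_7d_0q=O(\ell^{-3}s^{-3/5})$. Lemma \ref{integrals} now gives
\[
Kq,\ K'q=O(\ell^{-1/10}s^{-3/5}),\qquad K''\pi_7d_0q=O(\ell^{-7/4}s^{-3/5}).
\]
Let $\eta\coloneqq\chi Kq$ and $\eta'\coloneqq\chi K'q$. On $\{\ell\geq2\ell_1\}$, Taylor's formula yields
\[
\Theta(\f_2)-\psi_2=q+Jd_0\eta-d_0\eta'+O(\ell^{-2}s^{-3/5})=O(\ell^{-7/4}s^{-3/5}).
\]
The last bound also holds on $\{\ell\leq2\ell_1\}$, where $E_1$, $d\eta$ and $d\eta'$ are $O(s^{-3/5})$. We conclude by the first part of Lemma \ref{integrals}.
\end{proof}

For large $R$, the structure $\f_2$ has the same uniform properties as $\f_1$. Let $\mathscr E$ be the $L^2$-closure of $d\Omega^2_c(M)$. The next proof adapts Joyce's argument for compact manifolds \cite[Thm.~10.3.7]{Joy}.

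\begin{lemma}\label{perturb}
For large $R$, there is a smooth invariant $\xi\in\mathscr E$ such that $\|\xi\|_{H^6}\leq CR^{-1/10}$ and $\f\coloneqq\f_2+\xi$ is torsion-free.
\end{lemma}
\begin{proof}
All operators refer to $\f_2$, and we let $E_2\coloneqq*\f_2-\psi_2$. By bounded geometry, $H^6$ is an algebra and it embeds into $C^2$, with uniform constants. The $L^2$-orthogonal projection $P$ onto $\mathscr E$ satisfies $(d+d^*)P\beta=d^*\beta$. By local elliptic estimates, it is uniformly bounded on $H^6$.

Given a small 3-form $\xi$, define a function $\lambda$ and a 1-form $\alpha$ by $\lambda\f_2=\frac73\pi_1\xi$ and $\alpha\W\f_2=2*\pi_7\xi$. The derivative of $\Theta$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$, so
\[
\Theta(\f_2+\xi)=(1+\lambda)*\f_2+\alpha\W\f_2-*\xi+Q(\xi),
\]
where $Q$ is a smooth fibrewise map vanishing to second order at $\xi=0$. By Lemma \ref{improve} and the contraction principle, the equation
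\[
\xi=P*\big((1+\lambda)E_2+Q(\xi)\big)
\]
has a unique small solution in $H^6$. It is invariant by uniqueness, and $\|\xi\|_{H^6}\leq CR^{-1/10}$. The forms $\xi$ and $*\xi-(1+\lambda)E_2-Q(\xi)$ are closed. This first order system has injective symbol, so $\xi$ is smooth. Moreover,
\[
d\Theta(\f)=d\lambda\W\psi_2+d\alpha\W\f_2.
\]
As $\f$ is closed, the left-hand side has no seven-dimensional component with respect to $\f$. Hence, in $L^2$-norms,
\begin{equation}\label{joy}
\|d\lambda\W*\f_2+\pi_7(d\alpha)\W\f_2\|\leq CR^{-1/10}\left(\|d\lambda\|+\|d\alpha\|\right).
\end{equation}
Since $M$ is complete and $\lambda,\alpha\in H^1$, Stokes' Theorem gives
\[
\int_Md\alpha\W d\alpha\W\f_2=0,\qquad\int_Md\lambda\W d\alpha\W*\f_2=\int_Md\lambda\W d\alpha\W E_2.
\]
The first identity reads $\|\pi_{14}d\alpha\|^2=2\|\pi_7d\alpha\|^2$. The second one bounds the inner product of the two summands on the left of \eqref{joy} by $CR^{-1/10}\|d\lambda\|\|d\alpha\|$. Thus, the left-hand side of \eqref{joy} is at least $c(\|d\lambda\|+\|d\alpha\|)$. For large $R$, we get $d\lambda=0$ and $d\alpha=0$, so $d\Theta(\f)=0$.
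\end{proof}

It remains to find the graph of $\f$. For a closed invariant 3-form $\phi$, the function $I_3\phi$ is constant, and it vanishes because there are singular orbits. So $I_2\phi$ is closed and vanishes on the orbits. As $\pi_1(M)$ is generated by loops in an orbit, $I_2\phi=d\nu_\phi$ for some invariant map $\nu_\phi:M\to\R^3$. Similarly, $I_3$ sends closed invariant 4-forms to exact 1-forms. In particular, $(M,\f)$ is toric.

The vector field generated by $v_e$ vanishes on the connected submanifold $M_e\coloneqq\pi^{-1}(e)$. Hence, every invariant form $\beta$ satisfies
\begin{equation}\label{onedge}
I_2\beta\times v_e=0,\qquad I_3\beta=0\qquad\mbox{at the points of }M_e.
\end{equation}
It follows that $\nu_\phi\times v_e$ and $\mu$ are constant on $M_e$. Outside the sets $\{|z-p|\leq3\rho_0\}$, the forms $\f_2-\f[U]$ and $\psi_2-\psi[U]$ are differentials of bounded invariant forms. Thus, $I_2\f_2$ and $I_3\psi_2$ have primitives $\nu'$ and $\mu'$ at bounded distance from $x$ and $t$. By \eqref{onedge}, they satisfy $(\nu'-x)\times v_e=0$ and $\mu'=t$ on the part of $M_e$ outside those sets, hence on all of $M_e$. We write
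\[
(\nu,\mu)=(\nu'+\nu_\xi,\ \mu'+w),\qquad dw=I_3(\Theta(\f)-\psi_2).
\]

The functions $w$ and $\nu_\xi$ have oscillation at most $CR^{-1/10}$. Indeed, by Lemmas \ref{improve} and \ref{perturb} and the local Sobolev inequality,
\[
\sum_{z\in\Z^4}\ \sup_{\pi^{-1}(B(z,10))}|dw|^2\leq CR^{-1/5}.
\]
Interpolating the values of $w$ over $\Z^4$ with a periodic partition of unity, we get a function $\overline w$ on $\R^4$ such that $\sup|w-\overline w\circ\pi|$, $\|d\overline w\|_{L^2}$ and $\|d\overline w\|_{L^\infty}$ are at most $CR^{-1/10}$. By the Sobolev inequality of $\R^4$, the same bound holds for $\overline w$ minus a constant in $L^4$, and then in $L^\infty$. The argument for $\nu_\xi$ is identical. We normalize $w$ so that $|w|\leq CR^{-1/10}$.

We can also normalize $\nu_\xi$ so that $\nu_\xi\times v_e=0$ on every $M_e$. To see this, first require $\nu_\phi$ to have mean zero on a fixed ball, and let $c_e(\phi)$ be the value of $\nu_\phi\times v_e$ on $M_e$. On a compact invariant neighbourhood $\T^2\times B^5$ of an orbit over the interior of $e$, the form $\phi$ has a primitive $\beta$ of least $L^2$-norm. It is smooth and invariant, and it depends continuously on $\phi$ in $L^2$. The constant $k\coloneqq\nu_\phi-I_2\beta$ then depends continuously on $\phi\in L^2$ by the Poincar\'e inequality, and $c_e(\phi)=k\times v_e$ by \eqref{onedge}. Now, $\xi$ is an $L^2$-limit of differentials of invariant 2-forms. For these, the family $(c_e)_e$ belongs to the finite-dimensional space $\{(k\times v_e)_e\ |\ k\in\R^3\}$, again by \eqref{onedge}. So the same is true for $\xi$, as required.

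With these choices, $(\nu,\mu)$ is at bounded distance from $\pi$, hence it is proper. The induced map $M/\T\to\R^4$ is a local homeomorphism by \cite{MaSw}, so it is a covering and therefore a homeomorphism. The function $\mu$ is constant over each component of $\Gamma_R$, where it differs from $t$ by at most $CR^{-1/10}$. Up to this shift, $(\nu,\mu)$ maps $M_e$ into the line containing $e$. It follows that the orbit over a vertex is mapped to that vertex. By injectivity and the bounded distance from $\pi$, the image of $M_e$ is precisely $e$. This completes the proof of the statement used in the previous section.

\begin{proposition}\label{exist}
For every sufficiently large $R$, the manifold $(M,\f)$ is a complete toric $\Gt$-manifold with bounded curvature, bounded generators $X_i$ and quartic volume growth. Its multi-moment map induces a homeomorphism $M/\T\to\R^4$, and its graph is obtained from $\Gamma_R$ by translating each component by at most $CR^{-1/10}$ in the $t$-direction.
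\end{proposition}

\end{document}
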